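# The Huang–Yang formula for a doped interacting band insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin-½ fermions on $\mathbb Z^3$ that form a band insulator and have a weak finite-range interaction of either sign. We prove that the insulating phase ends in a continuous transition, located exactly at the edge of the interacting quasi-particle band. At small doping $\rho$ the ground state energy obeys the Huang–Yang formula up to $O(\rho^{22/9})$, with the band and the scattering length of the quasi-particles in place of the bare ones. The coupling is fixed and the thermodynamic limit is taken first. We also obtain the scaling form of the pressure near the critical point. The proof removes the polarization of the filled bands by two quasi-local unitaries and then completes a single square, which yields both the lower and the upper bound.

## 1. Introduction

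In 1957 Huang and Yang [HY] predicted that spin-½ fermions with kinetic energy $|k|^2$, small density $\rho$ and scattering length $a$ have ground state energy density
$$\tfrac35(3\pi^2)^{2/3}\rho^{5/3}+2\pi a\rho^2+c_{\rm HY}a^2\rho^{7/3}+o(\rho^{7/3}),\qquad c_{\rm HY}=\tfrac{12}{35}(11-2\ln2)(3\pi^2)^{1/3}.\tag{1.1}$$
In a solid, the dilute gas consists of a few carriers added to an insulator. Kohn [Ko] argued in the same year that one such carrier moves as a free particle with a renormalized mass, although it interacts with all the valence electrons. The theory of filling-controlled metal–insulator transitions extends this picture to a positive density of carriers [IFT, Sa]. It predicts a continuous transition with $\rho\sim(\mu-\mu_c)^{3/2}$, and the equation of state of a dilute Fermi gas.

For repulsive particles in empty space, (1.1) is now a theorem. The first two terms were proved by Lieb, Seiringer and Solovej [LSS], and at positive temperature by Seiringer [Se]. The third was proved by Giacomelli, Hainzl, Nam and Seiringer [GHNS1, GHNS2], with error $O(\rho^{7/3+1/120})$, and by Chen, Wu and Zhang [CWZ], who also treat low positive temperatures. The first two terms are known for the repulsive Hubbard model [Gi, SY], and a two-dimensional upper bound is given in [HSS]. In all these works the state at zero density is the empty state, and the interaction is non-negative.

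For insulators, it is known that the gap of free fermions survives weak interactions [Ha, DS]. One-particle bands have been constructed for weakly coupled lattice systems [Ya]. These results stop before the density of carriers becomes positive. The band-edge transition of an interacting chain was analyzed by Bonetto and Mastropietro [BM]. In three dimensions, to our knowledge, even the continuity of the transition was open.

We prove the predicted picture through the Huang–Yang order. Two features distinguish the problem from (1.1). The undoped state is correlated and carries an energy of order one per site, while we need an accuracy $o(\rho^{7/3})$. Moreover, the filled bands mediate forces of no definite sign between any number of carriers.

### 1.1. The Model & the Energies

Let $\Lambda_L=(\mathbb Z/L\mathbb Z)^3$, with finitely many orbitals per site and spin $\sigma\in\{\uparrow,\downarrow\}$. On the fermionic Fock space we consider
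$$H=d\Gamma(h\otimes 1_{\rm spin})+\lambda V .$$

- **(A1)** The hopping $h$ is real symmetric, translation invariant and of finite range. Its Bloch matrix $h(k)$ is invertible for every $k$.
- **(A2)** The lowest positive eigenvalue $\epsilon^0(k)$ of $h(k)$ attains its minimum only at $k=0$. There it is simple and has positive definite Hessian.
- **(A3)** $V$ is the sum of the translates of a real, self-adjoint, finitely supported operator that commutes with the particle number and with spin rotations.

An example is the on-site Hubbard interaction with $h(k)=\begin{pmatrix}w&1\\1&-w\end{pmatrix}$, where $w=4-\sum_i\cos k_i$.

We measure the particle number $Q$ and the crystal momentum $k$ relative to the state with all negative bands filled. Let $E_L(Q,k)$ be the lowest eigenvalue of $H$ in the sector $(Q,k)$. The energy density
$$e(\rho)=\lim_{L\to\infty,\ Q/L^3\to\rho}L^{-3}\min_kE_L(Q,k)$$
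exists and is convex by standard arguments [Ru]. The doping $\rho(\mu)$ is any minimizer of $e(\rho)-\mu\rho$. The pressure is $p(\mu,T)=\lim TL^{-3}\ln\operatorname{Tr}e^{-(H-\mu Q)/T}$.

### 1.2. Main Theorem

**Theorem 1.1 (Huang–Yang formula for a doped insulator).** *Assume (A1)–(A3). There are $\lambda_0,k_0>0$ such that the following holds for $|\lambda|\le\lambda_0$.*

*(i) The limits*
$$\mu_c+\epsilon(k)=\lim_{L\to\infty,\ k_L\to k}\big[E_L(1,k_L)-E_L(0,0)\big],\qquad |k_L|\le k_0,$$
$$g=\lim_{L\to\infty}L^3\big[E_L(2,0)-2E_L(1,0)+E_L(0,0)\big]$$
*exist. Here $\mu_c>0$, and $\epsilon$ is smooth and even, with $\epsilon(k)=k\cdot Mk+O(|k|^4)$ and $M>0$. Put $b=(\det M)^{1/3}$ and $a=g/(8\pi b)$.*

*(ii) Let $e_{\rm qp}(\rho)$ be the energy density of free spin-½ fermions with dispersion $\epsilon$. As $\rho\downarrow0$,*
$$e(\rho)=e(0)+\mu_c\rho+e_{\rm qp}(\rho)+2\pi ba\rho^2+c_{\rm HY}\,ba^2\rho^{7/3}+O(\rho^{22/9}).\tag{1.2}$$

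*(iii) We have $\rho(\mu)=0$ for $0\le\mu\le\mu_c$. As $q=\sqrt{(\mu-\mu_c)/b}\downarrow0$,*
$$\rho(\mu)=\frac{q^3}{3\pi^2}\Big(1-\frac{2aq}{\pi}+O(q^{7/6})\Big).\tag{1.3}$$

**Theorem 1.2 (Pressure for $T>0$).** *Under the same assumptions, as $T+|\mu-\mu_c|\to0$,*
$$p(\mu,T)=-e(0)+\frac{2T}{(2\pi)^3}\int_{\mathbb R^3}\ln\big(1+e^{(\mu-\mu_c-b|k|^2)/T}\big)dk+O\big((T+|\mu-\mu_c|)^{11/4}\big).\tag{1.4}$$

**Remark 1.3.** The coefficients in (1.2) are determined by the sectors $Q=0,1,2$, and they contain all orders in $\lambda$. The definition of $a$ is the finite-volume one of [HY, Lu]. For the on-site Hubbard interaction, $g=\lambda\sum_i|\varphi_i|^4+O(\lambda^2)$, where $\varphi$ is the normalized Bloch vector at the band minimum (see Section 6.1). So both signs of $a$ occur.

**Remark 1.4.** We have $e_{\rm qp}(\rho)=\frac35b(3\pi^2)^{2/3}\rho^{5/3}+c_4\rho^{7/3}+O(\rho^3)$, where $c_4$ comes from the quartic part of $\epsilon$. This is why we keep the exact band in (1.2). Hole doping is covered by a particle–hole transformation.

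**Remark 1.5.** We need weak coupling and a single band minimum. Formula (1.2) does not decide whether the doped system is a normal or a paired state, since pairing energies are expected to be smaller than any power of $\rho$.

### 1.3. Outline of the Proof

The first unitary is the spectral flow [HW, BMNS], combined with the continuity argument of [BH, Ha]. Because it commutes with translations, it transports the lowest one-carrier states as well as the ground state.

The two-carrier threshold lies at the bottom of a continuum, so the spectral flow does not apply to it. We construct the zero-energy scattering state directly and rotate its cloud of electron–hole pairs away by a second quasi-local unitary. After this step, every remaining many-body force is *quadratic* in the deviation of the state from two-body scattering. Thus we can dispense with positivity of the interaction.

We then complete a square, a method used for the lower bound in [GHNS2]. Our square includes the scattering of carriers just outside the Fermi sea, which corresponds to the cubic renormalization of [CWZ]. We write energy denominators through heat kernels as in [GHNS1], and split modes by their distance from the Fermi surface as in [CWZ, GHNS2]. The result is a two-sided operator inequality. Its square almost annihilates a coupled-cluster state [CK], which gives the upper bound.

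Section 2 contains the tools. Section 3 states three propositions, and Section 4 deduces the theorems from them. The propositions are proved in Sections 5–7.

**Notation.** Constants depend only on $h$ and $V$, and on $n$ where indicated. We write $A\lesssim B$ for $A\le CB$, and $|A|^2=A^*A$. A *smooth* function of $k$ has derivatives bounded uniformly in $L$ and $\lambda$. The density is always fixed before $L$ is taken large.

## 2. Fock Space and Local Operators

### 2.1. Electrons, Holes and Soft Modes

A smooth periodic family of projections on $\mathbb T^3$ with $P(-k)=\overline{P(k)}$ has a smooth periodic orthonormal frame [Pa, Theorem 1]. We choose such frames for the positive and the negative bands of $h$, and exchange particles and holes in the negative ones.

This gives fermion operators $a_y$, where $y$ consists of a site $x_y$ and an internal label. Their vacuum $\Omega$ is the state with filled negative bands. Up to a constant, the free Hamiltonian is $d\Gamma(\omega_0)$ with $\omega_0\ge c>0$. The operator $Q$ counts electrons minus holes. Let $\mathcal N=\sum_ya_y^*a_y$, and let $P_j$ project onto $\mathcal N=j$.

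Fix $k_0,\gamma>0$ with two properties. First, the band $\epsilon^0$ is simple for $|k|\le2k_0$. Second, at $\lambda=0$ the ground state, and the lowest spin doublet in each sector $(1,k)$ with $|k|\le k_0$, lie $2\gamma$ below the next level. This is possible by (A2), because a state with $Q=1$ and a hole costs at least $2\epsilon^0(0)$.

The Bloch modes $\hat c_{k\sigma}$ of this band with $|k|\le k_0$, taken with a smooth Bloch vector, are called *soft*. All other modes are *hard*, and $\mathcal N_{\rm hard}$ counts them. We set
$$c_{x\sigma}(f)=L^{-3/2}\sum_{|k|\le k_0}\overline{f(k)}\,e^{ikx}\hat c_{k\sigma},\qquad \|c_{x\sigma}(f)\|^2=L^{-3}\sum_k|f(k)|^2.$$
Then $a_y=c_{0\sigma}(f_y)+a_y^{\rm hard}$, where $f_y$ is $e^{-ikx_y}$ times a smooth function.

With $\langle y\rangle=1+|x_y|$, $\varpi(y)=\langle y\rangle^{-6}$ and $B_x(y,z)=a_{x+z}a_{x+y}$, define
$$\mathcal N_2=\sum_{x,y,z}\varpi(y)\varpi(z)|B_x(y,z)|^2,\qquad \mathcal N_3=\sum_{x,y,z,z'}\varpi(y)\varpi(z)\varpi(z')|a_{x+z'}B_x(y,z)|^2 .$$

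### 2.2. Locality

An operator has *size* $\alpha$ if it is the sum over all translates of $\sum_{r\ge0}A_r$. Here $A_r$ is even, is supported in the ball of radius $r$ about $0$, and satisfies $\|A_r\|\le C_n\alpha(1+r)^{-n}$ for every $n$.

**Lemma 2.1.** *The commutator of operators of sizes $\alpha$ and $\alpha'$ has size $\alpha\alpha'$. The following operations preserve size:*

1. *conjugation by the propagator, over a time at most one, of a time-dependent generator of size one;*
2. *the map $W\mapsto\int\phi(t)e^{itH}We^{-itH}dt$, for $H$ of finite range and $\phi$ decaying faster than any power;*
3. *the change of variables in Section 2.1.*

*If the local terms of the data converge as $L\to\infty$, so do those of the result.*

These are standard consequences of the fermionic Lieb–Robinson bound [NSY, Theorem 3.1 and Section 4]. See [BH, Lemmas 1 and 2], [BMNS] and [Ha, Lemma 1].

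### 2.3. Normal Ordering

Write the occupation basis as $a^*(S)\Omega$. For $\xi\perp\Omega$, let $\xi_{x,r}$ be obtained by keeping the configurations $S$ of diameter $r$ that occupy the site $x$, and dividing each coefficient by the number of occupied sites. Then $\sum_{x,r}\xi_{x,r}=\xi$. Let $P_{x,r}$ project onto the states with no particle within distance $r$ of $x$, and put
$$\mathcal C_x(\xi)=\sum_{r,S}\xi_{x,r}(S)\,a^*(S)P_{x,r},\qquad\mathcal C(\xi)=\sum_x\mathcal C_x(\xi).$$
The $r$-th term has norm $\|\xi_{x,r}\|$. The map $\mathcal C$ is linear and $\mathcal C(\xi)\Omega=\xi$. If $\xi$ is supported in a ball of radius $r$, then $\mathcal C(\xi)$ is supported in the ball of radius $3r$ and has norm at most $C(1+r)^4\|\xi\|$.

**Lemma 2.2.** *Let $W=W^*$ have size $\alpha$, with $W\Omega=0$. Let $F$ be multiplication by $(1+\operatorname{diam}S/r_0)^n$, where $r_0\ge1$. Then, on $\Omega^\perp$,*
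$$\pm W\le C\alpha\mathcal N,\qquad\big\|\mathcal N^{-1/2}(FWF^{-1}-W)\mathcal N^{-1/2}\big\|\le C_n\alpha/r_0 .$$

*Proof.* Take the local terms $A$ self-adjoint. Replace each by $A-\langle\Omega,A\Omega\rangle-\mathcal C(\xi)-\mathcal C(\xi)^*$, where $\xi$ is the part of $A\Omega$ orthogonal to $\Omega$. The subtracted terms sum to zero, by linearity and $W\Omega=0$. Each new term vanishes, from both sides, on states in which its ball is empty. This gives the first bound.

Next fix the configuration outside a ball of radius $r$. Over the non-empty configurations inside, the diameter varies by at most $2r$. So $F^{\pm1}$ is constant up to a relative error $C_n(1+r)^n/r_0$, which gives the second bound. ∎

Call $W=W^*$ *admissible* if it has size $|\lambda|$, commutes with $Q$, and satisfies
$$W\Omega=0,\qquad P_1WP_1=0,\qquad W\hat c^*_{k\sigma}\Omega=0\ \text{ for all soft modes}.$$

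**Lemma 2.3.** *An admissible $W$ can be written as*
$$W=\sum_x\langle B_x,wB_x\rangle+(G_1+G_2+{\rm h.c.})+W_3,$$
$$G_1=\sum_{x,y}\mathcal C_x(\xi_y)\,a_y^{\rm hard},\qquad G_2=\sum_{x,y,z}\mathcal C_x(\xi_{yz})\,a_za_y .$$
*Here $w$ is a Hermitian matrix indexed by pairs $(y,z)$, with rapidly decaying entries of order $\lambda$. The vectors $\xi_y$ and $\xi_{yz}$ contain at least three particles. Their pieces $(\cdot)_{x,r}$ are of order $\lambda$ and decay rapidly in $r$, $|x-x_y|$ and $|x-x_z|$. Finally, $\pm W_3\le C|\lambda|\mathcal N_3$.*

*Proof.* Start from the local terms of Lemma 2.2. From each, subtract the normal-ordered one-body and two-body operators that reproduce its matrix elements between states with at most two particles. The one-body operators sum to zero, and the two-body ones give $w$.

From the remainder $A'$ subtract $\sum_y\mathcal C(A'a_y^*\Omega)a_y+{\rm h.c.}$ From the new remainder $A''$ subtract $\frac12\sum_{y,z}\mathcal C(A''a_y^*a_z^*\Omega)a_za_y+{\rm h.c.}$ Only modes in the support contribute, so radii and norms grow at most polynomially. What is left is self-adjoint and vanishes unless its ball contains three particles. This gives $W_3$.

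By linearity $\xi_y=Wa_y^*\Omega$. Hence $\sum_yf(y)\xi_y=0$ for every soft $f$, and only $a_y^{\rm hard}$ appears in $G_1$. ∎

The adjoints of $\mathcal C_x(\xi_y)$ and $\mathcal C_x(\xi_{yz})$ need three particles near $x$. So the Cauchy–Schwarz inequality gives
$$\pm(G_1+G_1^*)\le C|\lambda|(\mathcal N_3+\mathcal N_{\rm hard}),\qquad\pm(G_2+G_2^*)\le C|\lambda|(\mathcal N_3+\mathcal N_2).\tag{2.1}$$

## 3. Renormalized Hamiltonian and Main Propositions

### 3.1. Dressing of the Insulator

**Proposition 3.1.** *For small $\lambda$ there is a unitary $U_1$, commuting with $Q$, translations and spin rotations, such that*
$$U_1^*HU_1=E_L(0,0)+\mu_LQ+\mathcal T+W,\qquad\mathcal T=d\Gamma(\omega),$$
*with $W$ admissible. The symbol $\omega$ is smooth. It is at least $c$ on the hard modes, and on the soft modes it equals an even function $\epsilon_L$ with $c|k|^2\le\epsilon_L(k)\le C|k|^2$. We have $\mu_L+\epsilon_L(k)=E_L(1,k)-E_L(0,0)$, and both $\mu_L$ and $\epsilon_L$ converge as $L\to\infty$. Moreover,*
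$$\pm W\le C|\lambda|\big(d\Gamma(\omega^{5/4})+L^{-3}\big).\tag{3.1}$$

From now on we write $\epsilon$ for $\epsilon_L$ in finite volume.

### 3.2. Two-Carrier Renormalization

Let $\delta>0$ be small, and put
$$k_F=\delta^{1/2},\qquad B_F=\{k:\epsilon(k)\le\delta\},\qquad\rho_0=|B_F|/L^3 .$$
Let $\ell_0=C_0k_F$, with $C_0$ so large that $\epsilon\ge4\delta$ for $|k|\ge\ell_0/2$. Let $\theta_0$ be a smooth radial cut-off on the scale $\ell_0$, equal to $1$ for $|k|\le\ell_0$ and to $0$ for $|k|\ge2\ell_0$. Define
$$\beta_x=c_{x\downarrow}(\theta_0)c_{x\uparrow}(\theta_0),\qquad\hat\beta_P=L^{-3/2}\sum_xe^{-iPx}\beta_x .$$
For a translation-invariant two-particle vector $\psi$, the *kernel* is defined by $B_x(y,z)\psi=\psi(y,z)\Omega$.

**Proposition 3.2.** *There are a unitary $U_2$ commuting with $Q$, and a smooth even function $v$ supported in $|k|\le k_0/8$, both independent of $\delta$, with the following properties. The number $g_L=v(0)$ is real, and*
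$$E_L(2,0)-2E_L(1,0)+E_L(0,0)=g_LL^{-3}+O(L^{-4}).\tag{3.2}$$
*With $D_x=c_{x\downarrow}(1)c_{x\uparrow}(v)$, the operator $\mathcal H=U_2^*(\mathcal T+W)U_2$ satisfies*
$$\mathcal H=\mathcal T+2\operatorname{Re}\sum_xD_x^*\beta_x-\sum_P\kappa(P)|\hat\beta_P|^2+\mathcal E,\qquad\pm\mathcal E\le C|\lambda|\mathcal D+Ck_F^8L^3.\tag{3.3}$$
*Here $\kappa$ is real and smooth, with $\kappa(0)=g_L-\Gamma_0+o(1)$ and $\Gamma_0=L^{-3}\sum_{k\ne0}|v(k)|^2/2\epsilon(k)$. The defect is*
$$\mathcal D=\mathcal N_{\rm hard}+\sum_{x,y,z}\varpi(y)\varpi(z)\Big(|B_x(y,z)-\psi(y,z)\beta_x|^2+|a_{x+y}\beta_x|^2\Big),$$
*where $\psi=\sum_k\hat\psi(k)\hat c^*_{k\uparrow}\hat c^*_{-k\downarrow}\Omega$, with $\hat\psi(0)=L^3+O(1)$ and $\hat\psi(k)=-v(k)/2\epsilon(k)$ for $k\neq0$.*

### 3.3. Completion of the Square

Let $\Phi$ be the soft Fermi sea, with $B_F$ filled for both spins. Its *excitations* are annihilated by $d_{k\sigma}=\hat c_{k\sigma}^*$ for $k\in B_F$, by $d_{k\sigma}=\hat c_{k\sigma}$ for the other soft $k$, and by the hard operators. Let $1_F$ be the indicator function of $B_F$, and put $\pi=1-1_F$.

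Set $\tau=1/\delta$, $\eta=k_F^8$ and $\nu(k)=|\epsilon(k)-\delta|+\eta$. On hard modes, $\nu$ denotes $\omega\mp\delta+\eta$, according to the charge. Define
$$D_x^t=c_{x\downarrow}(\pi e^{-t\nu})\,c_{x\uparrow}(\pi e^{-t\nu}v),\qquad\beta^t_{0,x}=c_{x\downarrow}(1_Fe^{-t\nu})\,c_{x\uparrow}(1_Fe^{-t\nu}),$$
$$\beta_{1,x}=\beta_x-\beta^0_{0,x},\qquad\gamma_x^t=\beta^t_{0,x}+1_{t\le\tau}\,\beta_{1,x}.$$
The shifts and the square are
$$S_{k\sigma}=-\int_0^\infty dt\sum_x\begin{cases}[\hat c_{k\sigma},D_x^{t*}]\,\gamma_x^t,&k\notin B_F,\\ D_x^{t*}\,[\hat c^*_{k\sigma},\beta^t_{0,x}],&k\in B_F,\end{cases}$$
$$\mathcal R=\sum_{k,\sigma}\nu(k)|d_{k\sigma}-S_{k\sigma}|^2+d\Gamma(\nu|_{\rm hard})\ \ge0 .$$
With $k'=k_1+k_2-k$, put
$$E_2=L^{-9}\sum_{k_1,k_2\in B_F}\sum_k|v(k)|^2\Big[\frac{1_{k\ne0}}{2\epsilon(k)}-\frac{\pi(k)\pi(k')}{\nu(k)+\nu(k')+\nu(k_1)+\nu(k_2)}\Big].$$

**Proposition 3.3.** *For small $\lambda$ and $\delta$, and large $L$,*
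$$\mathcal H=2\sum_{k\in B_F}\epsilon(k)+(g_L\rho_0^2+E_2)L^3+(\delta+g_L\rho_0)(Q-2\rho_0L^3)+\mathcal R+\mathcal E',$$
*where $\pm\mathcal E'\le\frac12\mathcal R+Ck_F^{22/3}L^3$.*

We shall use two bounds on the norms of the factors above:
$$L^{-3}\sum_{|k|\le k_0}e^{-t\nu}\lesssim\mathfrak p_t^2:=t^{-3/2}+\frac{k_F}t,\qquad L^{-3}\sum_{|k|\lesssim k_F}e^{-t\nu}\lesssim\mathfrak q_t^2:=\frac{k_F^3}{1+t/\tau}.\tag{3.4}$$
They hold for the corresponding integrals. They hold for the sums when $L$ is large, uniformly in $t$ because $\nu\ge\eta$.

For $k\notin B_F$ we have
$$S_{k\uparrow}=-\int_0^\infty dt\;v(k)e^{-t\nu(k)}L^{-3/2}\sum_xe^{-ikx}\,c^*_{x\downarrow}(\pi e^{-t\nu})\,\gamma_x^t,\tag{3.5}$$
and similarly for spin down. Plancherel's identity therefore gives, for every unit vector $\Psi$,
$$L^{-3}\sum_{k\notin B_F,\sigma}\|S_{k\sigma}\Psi\|^2\lesssim\Big(\int_0^\infty\mathfrak p_t\mathfrak q_t^2\,dt\Big)^2\lesssim k_F^5 .\tag{3.6}$$
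The same bound holds with $\beta_0^t$ in place of $\gamma^t$.

## 4. Proof of the Main Theorem

Pass to a subsequence of $L$ along which $v$ converges with all its derivatives. For now, let $g$ denote the limit of $g_L$ along it. Given $\rho$, choose $\delta$ such that $2\rho_0\to\rho$.

### 4.1. The Constant $E_2$

**Lemma 4.1.** $\lim_{L\to\infty}E_2=c_{\rm HY}\,b^{-1}(g/8\pi)^2\rho^{7/3}+O(k_F^{15/2})$.

*Proof.* After a volume-preserving linear change of variables and a rescaling of energies by $b$, we have $\epsilon(k)=|k|^2+O(|k|^4)$. Also $|v(k)|^2=g^2+O(|k|^2)$.

We compare the limiting integral with the model in which $\epsilon=|k|^2$, $v\equiv g$, $\eta=0$, and $k\in\mathbb R^3$ is integrated last. The model equals $c_{\rm HY}(g/8\pi)^2\rho^{7/3}$ by [GHNS1]; the evaluation is restated in [GHNS2, Section 1]. There the variable is $k-k_1$ and the counterterm is $1/(2|k-k_1|^2)$. This changes the integral over a ball of radius $R$ only by $O(1/R)$.

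For $|k|\ge k_F^{1/2}$, expand in $k_1$ and $k_2$. The linear terms cancel, because $B_F=-B_F$. Both integrals are therefore $O(k_F^8\int|k|^{-4}dk)=O(k_F^{15/2})$.

For $Ck_F\le|k|\le k_F^{1/2}$, the two integrands differ by $O(1)$. This again contributes $O(k_F^{15/2})$.

For $|k|\le Ck_F$, the counterterms differ by $O(1)$. Let $E$ be the other denominator. Write $E^{-j}=\int t^{j-1}e^{-tE}dt$ for $j=1,2$, and drop one of the four exponential factors. Then (3.4) gives $\int E^{-1}\lesssim k_F^7$ and $\int E^{-2}\lesssim k_F^5$, also for the model. Since $E$ changes by $O(k_F^4)$ and $|v|^2$ by $O(k_F^2)$, the error on the common domain is $O(k_F^9)$. The two domains differ by a shell of volume $O(k_F^5)$ in one of the four momenta. Such a shell contributes at most $Ck_F^5\int\mathfrak q_t^4dt\lesssim k_F^9$. The radius of the model ball matches the density up to a relative error $O(k_F^2)$, which also contributes $O(k_F^9)$. ∎

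### 4.2. Proof of (1.2)

We work in the sector $Q=2|B_F|$.

*Lower bound.* Use Proposition 3.3 and $\mathcal R\ge0$.

*Upper bound.* Let $\Psi$ be the normalization of
$$e^{\mathcal S}\Phi,\qquad\mathcal S=-\int_0^\infty dt\sum_xD_x^{t*}\beta^t_{0,x}.$$
The operator $\mathcal S$ conserves $Q$ and is even in the excitation creation operators, of which it consists. So $[d_{k\sigma},\mathcal S]$ commutes with $\mathcal S$, and
$$d_{k\sigma}\Psi=[d_{k\sigma},\mathcal S]\Psi .$$
For $k\in B_F$ the right side is $S_{k\sigma}\Psi$, so these modes do not contribute to $\mathcal R$. Neither do the hard modes.

By (3.6), the expected number of particles outside $B_F$ is at most $Ck_F^5L^3$. Every term of $\beta_1$ annihilates such a particle, and hence $\sum_x\|\beta_{1,x}\Psi\|^2\lesssim k_F^8L^3$. For $k\notin B_F$,
$$(d_{k\sigma}-S_{k\sigma})\Psi=\int_0^\tau dt\sum_x[\hat c_{k\sigma},D_x^{t*}]\beta_{1,x}\Psi .$$
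Using $\nu^{1/2}e^{-t\nu}\lesssim\min(1,t^{-1/2})$ and (3.4), we obtain
$$\langle\Psi,\mathcal R\Psi\rangle\lesssim\Big(\int_0^\tau\min(1,t^{-5/4})\,dt\Big)^2k_F^8L^3\lesssim k_F^8L^3 .$$
Proposition 3.3 now gives the matching upper bound.

Together with Proposition 3.1 and Lemma 4.1, the two bounds prove (1.2). The functions $e$ and $\epsilon$ do not depend on the subsequence, so (1.2) determines $g$. Hence the whole sequence $g_L$ converges. With (3.2), this completes the proof of (i). ∎

### 4.3. Proof of (1.3) and (1.4)

The gap of Section 5 gives $e(\rho)\ge e(0)+c|\rho|$. By (1.2) and convexity, $e(\rho)>e(0)+\mu_c\rho$ for all $\rho>0$. Thus $\rho(\mu)=0$ on $[0,\mu_c]$, and $\rho(\mu)\downarrow0$ as $\mu\downarrow\mu_c$.

As in [Se], we bound derivatives by difference quotients. With the step $\rho^{25/18}$, formula (1.2) shows that every subgradient of $e$ at $\rho$ satisfies
$$\mu=\mu_c+b(3\pi^2\rho)^{2/3}+4\pi ba\rho+O(\rho^{19/18}).$$
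Inverting this relation gives (1.3).

By (3.1), $p+e(0)$ lies between the pressures of free fermions with energies $\omega\pm C|\lambda|\omega^{5/4}$ and chemical potential $\mu-\mu_c$. Put $s=T+|\mu-\mu_c|$. The hard modes contribute $O(e^{-c/T})$. Replacing the soft energies by $k\cdot Mk$ costs at most
$$C\int|k|^{5/2}\min(1,e^{1-c|k|^2/s})\,dk\lesssim s^{11/4}.$$
This proves (1.4). ∎

## 5. Dressing of the Insulator

*Proof of Proposition 3.1.* Let $H_s$ be the Hamiltonian with coupling $s$. Choose a real odd function $\phi$, decaying faster than any power, with $\int\phi(t)e^{itE}dt=i/E$ for $|E|\ge\gamma$ [BMNS]. Put
$$K_s=\int\phi(t)e^{itH_s}Ve^{-itH_s}dt,\qquad\partial_sU(s)=iK_sU(s),\qquad U(0)=1 .$$
These operators commute with $Q$, translations and spin rotations. By Lemma 2.1,
$$U(s)^*H_sU(s)-H_0=\int_0^sU(s')^*\big(V+i[H_{s'},K_{s'}]\big)U(s')\,ds'\tag{5.1}$$
has size $|s|$. First-order perturbation theory shows that $U(s)$ transports any spectral projection, in any symmetry sector, that stays separated by $\gamma$ from the rest of that sector.

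Suppose that the gaps singled out in Section 2.1 are at least $\gamma$ for all couplings between $0$ and $s$. Then $\Omega$ is an eigenvector of (5.1). By Lemma 2.2, the operator $U(s)^*H_sU(s)$ minus its ground state energy lies between $(1\pm C|s|)d\Gamma(\omega_0)$. By the min–max principle in each sector, those gaps are in fact at least $3\gamma/2$ when $|s|\le\lambda_0$. By continuity, the supposition holds for all $|s|\le\lambda_0$.

Take $U_1=U(\lambda)$. Then $\Omega$ is the ground state of $U_1^*HU_1$. Also, $\hat c^*_{k\sigma}\Omega$ is a lowest eigenvector in the sector $(1,k)$, with an eigenvalue independent of $\sigma$.

Define $\omega$ as the one-body part of $U_1^*HU_1-E_L(0,0)-\mu_LQ$, and let $W$ be the rest. Then $W$ is admissible. The symbol $\omega$ is a smooth $O(\lambda)$ perturbation of the free one, and it converges as $L\to\infty$ by Lemma 2.1. Complex conjugation gives $E_L(1,k)=E_L(1,-k)$. So $\epsilon_L$ can be taken even, and the bounds on $\omega$ follow from (A2).

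For (3.1), Lemma 2.3 and (2.1) give $\pm W\lesssim|\lambda|(\mathcal N_{\rm hard}+\mathcal N_2)$. Pairs with a hard member are bounded by $\mathcal N_{\rm hard}$.

Split the soft modes into the zero mode and dyadic shells $|k|\sim\ell\ge1/L$, with number operators $\mathcal N^\ell$. In each pair let the higher shell act first, and bound the other factor by its norm $C\ell^{3/2}$. The soft pairs then contribute at most
$$CL^{-3}+C\Big(\sum_\ell\ell^{3/2}\|(\mathcal N^\ell)^{1/2}\Psi\|\Big)^2\lesssim L^{-3}+\sum_\ell\ell^{5/2}\langle\Psi,\mathcal N^\ell\Psi\rangle .$$
This is (3.1). ∎

## 6. Two-Carrier Renormalization

In this section we prove Proposition 3.2. Let $\mathcal V$ be the space of translation-invariant vectors with $Q=2$. Let $1_r$ project onto the configurations of diameter $r$. We call $\xi\in\mathcal V$ *localized of size* $\alpha$ if
$$\|1_r\xi\|\le C_n\alpha L^{3/2}(1+r)^{-n}\quad\text{for all }n .$$
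A sum of translates of a rapidly decaying local vector is localized.

Lemma 2.3 has the following consequence. *If $\xi$ is a two-particle soft vector in $\mathcal V$ with kernel bounded by $\alpha$, then $W\xi$ is localized of size $|\lambda|\alpha$.* Indeed, only $w$ and $G_2$ act on $\xi$.

### 6.1. The Scattering State

The null space of $\mathcal T$ in $\mathcal V$ is spanned by $\psi_0=L^3\hat c^*_{0\uparrow}\hat c^*_{0\downarrow}\Omega$. Let $P^\perp$ project onto its orthogonal complement.

Fix a smooth even function $\theta$ that equals $1$ near $0$ and is supported in $|k|\le k_0/8$. Let $\Theta$ multiply a soft pair with momenta $(k,-k)$ by $\theta(k)$, and vanish on all other states. Put
$$R_s=\mathcal T^{-1}P^\perp\Theta,\qquad R_h=\mathcal T^{-1}(1-\Theta).$$
We solve
$$\zeta=W\psi_0-WR_s\zeta-WR_h\zeta\tag{6.1}$$
in the norms $\|\zeta\|_n=L^{-3/2}\|\mathcal N^{-1/2}F\zeta\|$. Here $F$ is the weight of Lemma 2.2, with $r_0=r_0(n)$ large.

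A vector in $\mathcal V$ with at least four particles has at least $\mathcal N/4$ holes, so $\mathcal T\ge c\mathcal N$ on such vectors. Lemma 2.2, applied to $\mathcal T$, then gives
$$\|\mathcal N^{1/2}FR_hF^{-1}\mathcal N^{1/2}\|\le C$$
on this subspace. On two-particle vectors $R_h$ is a smooth Fourier multiplier, and the same bound holds. For large $r_0(n)$, the constant does not depend on $n$. Applying Lemma 2.2 to $W$, we get
$$\|WR_h\zeta\|_n\le C|\lambda|\,\|\zeta\|_n,$$
again with $C$ independent of $n$.

The vector $R_s\zeta$ is soft. Its kernel is bounded by $C\|\zeta\|_2$, because $L^{-3}\sum_{k\ne0}|k|^{-2}\le C$. So $WR_s\zeta$ is localized of size $|\lambda|\,\|\zeta\|_2$.

For small $\lambda$, the Neumann series therefore solves (6.1) in $\|\cdot\|_2$. The equation then bounds every $\|\zeta\|_n$ by $C_n|\lambda|$. Since $\mathcal N\lesssim(1+\operatorname{diam}S)^3$, both $\zeta$ and $\psi^\sharp:=-R_h\zeta$ are localized of size $|\lambda|$.

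All these vectors are spin singlets. Hence
$$\Theta\zeta=\sum_k\theta(k)\hat\zeta(k)\hat c^*_{k\uparrow}\hat c^*_{-k\downarrow}\Omega,$$
with $\hat\zeta$ smooth and even. Put
$$\psi_s=\psi_0-R_s\zeta,\qquad\psi_*=\psi_s+\psi^\sharp,\qquad g_L=\hat\zeta(0).$$
Then $W\psi_*=\zeta$ and $\mathcal T\psi_*=-P^\perp\zeta$, so that
$$(\mathcal T+W)\psi_*=g_LL^{-3}\psi_0 .\tag{6.2}$$
Pairing with $\psi_*$ shows that $g_L$ is real.

We have $\|\psi_0\|=L^3$ and $\|\psi_*-\psi_0\|\lesssim L^2$. By (6.2), $\mathcal T+W$ has an eigenvalue within $O(L^{-4})$ of $g_LL^{-3}$. By (3.1), $\mathcal T+W\ge cL^{-2}$ as a form on $P^\perp\mathcal V$, so this eigenvalue is the lowest one. This proves (3.2).

Finally, $g_L=L^{-3}\langle\psi_0,W\psi_0\rangle+O(\lambda^2)$. By Duhamel's formula, the integrand of (5.1) is Lipschitz in $s'$ in the sense of size. At $s'=0$ its commutator term has zero expectation in eigenstates of $H_0$. The term of $g_L$ linear in $\lambda$ is therefore $L^3$ times the second difference of the free expectations of $V$. This gives the formula in Remark 1.3.

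### 6.2. Removing the Cloud

Let $\theta_1$ be a smooth function equal to $1$ for $|k|\le k_0/2$ and supported in $|k|\le k_0$. Put
$$\chi_x=c_{x\downarrow}(\theta_1)c_{x\uparrow}(\theta),\qquad\chi=\sum_x\chi_x^*\Omega,\qquad X(\xi)=\sum_x\mathcal C_x(\xi)\chi_x-{\rm h.c.}$$
If $\xi\in\mathcal V$ is localized of size $\alpha$, then $X(\xi)$ has size $\alpha$. It commutes with $Q$ and annihilates all states with at most one particle.

For a two-particle vector $\psi_2\in\mathcal V$, write $\chi_x\psi_2=m\Omega$. Then
$$X(\xi)\psi_2=m\,\xi-L^{-3}\langle\xi,\psi_2\rangle\,\chi .\tag{6.3}$$
Put $|\xi|=L^{-3/2}\sum_r(1+r)\|1_r\xi\|$. If $\psi_2$ has bounded kernel, then $L^{-3}|\langle\xi,\psi_2\rangle|\lesssim|\xi|$.

Let $\psi_h=(1-P_2)\psi_*$, which is localized of size $|\lambda|$. We claim that
$$X(\xi)\psi_h\ \text{ is localized of size }|\lambda|\,|\xi| .\tag{6.4}$$
Decompose $\xi$, $\psi_h$ and $\chi_x$ into pieces of radii $r$, $r'$ and $r''$. In $\mathcal C_x(\xi)\chi_x\psi_h$, at least two particles of $\psi_h$ survive $\chi_x$. They must avoid the ball of radius $r$ about $x$, so $r\le2r'+r''$. In the adjoint term, the piece of $\xi$ must be part of a configuration of $\psi_h$, so $r\le2r'$. In both cases the result lies within distance $C(r'+r'')$ of $x$. The rapid decay in $r'$ and $r''$ proves (6.4).

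Now consider the path
$$\psi(t)=\psi_*-t\psi^\sharp+u(t)\chi,\qquad0\le t\le1,\qquad u(0)=0 .$$
Its part with at least four particles is $(1-t)\psi_h$. By (6.3), the equation $\dot\psi=X(\xi)\psi$ holds provided that
$$m(t)\,\xi+(1-t)X(\xi)\psi_h=-\psi^\sharp,\qquad\dot u=-L^{-3}\langle\xi,P_2\psi(t)\rangle,$$
where $m(t)=1+O(|\lambda|+|u|)$.

The first equation is real-linear in $\xi$. By (6.4), it has a unique solution with $|\xi|\lesssim|\lambda|$. This solution is localized of size $|\lambda|$ and is Lipschitz in $(t,u)$. The second equation is then an ordinary differential equation. It has a solution on $[0,1]$ with $u=O(\lambda)$.

Let $U_2^*$ be the propagator of $X(\xi(t))$ from $0$ to $1$. It maps $\psi_*$ to the soft two-particle vector
$$\psi=\psi_s+u(1)\chi .$$
It fixes all states with at most one particle. So $W':=\mathcal H-\mathcal T$ is admissible, by Lemma 2.1.

Put $v(k)=\theta(k)\big(\hat\zeta(k)-2u(1)\epsilon(k)\big)$. Then $\hat\psi$ has the form stated in Proposition 3.2. By (6.3), $\|U_2^*\psi_0-\psi_0\|\lesssim L^{3/2}$. Hence (6.2) becomes
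$$W'\psi=\sum_kv(k)\hat c^*_{k\uparrow}\hat c^*_{-k\downarrow}\Omega+\varrho,\qquad\|\varrho\|\lesssim L^{-3/2}.\tag{6.5}$$

### 6.3. Proof of (3.3)

Apply Lemma 2.3 to $W'$, and write $r_x=B_x-\psi\beta_x$. We have $\mathcal N_3\lesssim\mathcal D$. So $G_1$ and $W_3$ are bounded by $C|\lambda|\mathcal D$.

By (6.5), $\sum_{y,z}\psi(y,z)\xi_{yz}=G_2\psi=(1-P_2)\varrho$. Since $\mathcal C_x$ is linear,
$$G_2=\sum_{x,y,z}\mathcal C_x(\xi_{yz})\big(a_za_y-\psi(y,z)\beta_x\big)+\sum_x\mathcal C_x\big((1-P_2)\varrho\big)\beta_x .$$
The first sum is bounded by $C|\lambda|\mathcal D$, as in (2.1). The second has norm $o(L^3)$.

For the two-body term, put $\tilde D_x=\langle w\psi,B_x\rangle$. Then
$$\langle B_x,wB_x\rangle=2\operatorname{Re}\tilde D_x^*\beta_x-\langle\psi,w\psi\rangle|\beta_x|^2+\langle r_x,wr_x\rangle .$$
The sum over $x$ of the last term is bounded by $C|\lambda|\mathcal D$. By (6.5), $\langle\psi,w\psi\rangle=g_L-\Gamma_0+o(1)$.

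It remains to replace $\tilde D_x$ by $D_x$. Momentum conservation lets us insert $\theta_1$ in the first factor of $D_x$. Then $\tilde D_x-D_x$ is a pair operator with a rapidly decaying kernel of order $\lambda$, and $\sum_x(\tilde D_x-D_x)^*\Omega=P_2\varrho$.

Translate each monomial until its first mode sits at $x$, telescoping along a lattice path. The translated operator has the kernel of $P_2\varrho$, whose $\ell^1$ norm in the relative coordinate is $o(1)$. Summation by parts gives
$$\sum_x(\tilde D_x-D_x)^*\beta_x=\sum_{i=1}^3\sum_x\langle f_i,B_x\rangle^*(\beta_x-\beta_{x+e_i})+o(L^3),$$
with rapidly decaying $f_i$ of order $\lambda$.

Insert $B_x=\psi\beta_x+r_x$. Since $\|\beta_x-\beta_{x+e_i}\|\lesssim k_F^4$, the part with $r_x$ is bounded by $C|\lambda|(\mathcal D+k_F^8L^3)$. The other part adds to $\kappa$ a trigonometric polynomial that vanishes at $P=0$. This proves (3.3). ∎

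## 7. Completion of the Square

In this section we prove Proposition 3.3. Fix a unit vector $\Psi$, and write
$$\langle X\rangle=L^{-3}\langle\Psi,X\Psi\rangle,\qquad\langle X\rangle_0=L^{-3}\langle\Phi,X\Phi\rangle,\qquad\Delta X=\langle X\rangle-\langle X\rangle_0 .$$
Let $n$ be the expected number of excitations per site, and put $Y=1+k_F^{-7}\langle\mathcal R\rangle$. We write $g$ for $g_L$.

Let $\mathcal T_{\rm ex}=\sum\nu\,d^*d$, with the hard modes included. Then
$$\mathcal T=2\sum_{B_F}\epsilon+\delta(Q-2\rho_0L^3)+\mathcal T_{\rm ex}+O(\eta L^3).$$
Commuting $\mathcal T_{\rm ex}$ with $D^{t*}$ or with $\beta_0^t$ produces $-\partial_t$. Therefore
$$\sum_{k,\sigma}\nu\,d^*_{k\sigma}S_{k\sigma}=\int_0^\infty dt\sum_x\big(\partial_tD_x^{t*}\,\gamma_x^t+D_x^{t*}\,\partial_t\beta_{0,x}^t\big)=\sum_x\big(D_x^{\tau*}\beta_{1,x}-D_x^{0*}\beta_x\big).$$
Expanding $\mathcal R$, we obtain the exact identity
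$$\mathcal T_{\rm ex}+2\operatorname{Re}\sum_xD_x^*\beta_x=\mathcal R-\mathcal Z+2\operatorname{Re}\sum_x\big[(D_x-D_x^0)^*\beta_x+D_x^{\tau*}\beta_{1,x}\big],\tag{7.1}$$
where $\mathcal Z=\sum\nu|S_{k\sigma}|^2$. We write $\mathcal Z=\mathcal Z_{\rm in}+\mathcal Z_{\rm out}$, according to whether $k\in B_F$.

### 7.1. A-Priori Estimates

**Lemma 7.1.** *Let $A_1,\dots,A_N$, with $N\le6$, be excitation creation or annihilation operators of the form $c^\#(f_i)$, each placed at $x$ or at $x'$. Put $l_i=\|A_i\|$ and $u_i=\sup|f_i|$. Let $\check m$ be the kernel of a Fourier multiplier $m$, and let $X=\sum_{x,x'}\check m(x-x')A_1\cdots A_N$.*

*(a) If $A_N$ annihilates an excitation, then*
$$|\langle X\rangle|\lesssim\|m\|_\infty\, l_1\cdots l_{N-1}\,u_Nn^{1/2}.$$
*If in addition $A_1$ creates one and sits at the other point, then $l_1$ may be replaced by $u_1n^{1/2}$.*

*(b) In general,*
$$|\Delta X|\lesssim\|m\|_\infty\, n^{1/2}\sum_iu_i\prod_{j\ne i}l_j .$$

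*Proof.* The anticommutator of $A_i$ and $A_j$ is a function of $x-x'$. Its Fourier transform has normalized $\ell^1$ norm at most $l_il_j$. Absorbing it into $\check m$ multiplies the bound on $\|m\|_\infty$ by at most $l_il_j$.

So we may reorder the factors, keeping $A_N$ (and $A_1$) in place, until those at one point all stand to the left of those at the other. Plancherel's identity and the Cauchy–Schwarz inequality then give (a).

For (b), normal order with respect to $\Phi$. Every non-constant term ends with an annihilator or begins with a creator, so (a) or its adjoint applies. ∎

**Lemma 7.2.** *Let $\mathcal T_\flat=\sum\min(\nu,\delta)\,d^*d$. Then*
$$\langle\mathcal T_\flat\rangle\lesssim k_F^7Y,\qquad n\lesssim k_F^4Y,\qquad|\Delta\mathcal Z_{\rm in}|\lesssim k_F^8Y .$$

*Proof.* The operator $\mathcal Z_{\rm in}$ is an integral over $t$ and $t'$ of terms as in Lemma 7.1. Each has three excitation annihilators at $x$, followed by three creators at $x'$. With $s=t+t'$, the multiplier is $m=\nu1_Fe^{-s\nu}\lesssim(\tau+s)^{-1}$.

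Normal order these terms. Those in which a particle outside $B_F$ remains uncontracted are bounded, by Lemma 7.1(a), by
$$Cn\iint\frac{\mathfrak p_t\mathfrak q_t\,\mathfrak p_{t'}\mathfrak q_{t'}}{\tau+s}\,dt\,dt'\lesssim k_F^4n .$$
If both such particles are contracted, the remaining mode in $B_F$ carries a multiplier bounded by
$$C\iint\frac{\mathfrak p_s^2\mathfrak q_s^2}{\tau+s}\,dt\,dt'\lesssim k_F^4 .$$
Hence $|\Delta\mathcal Z_{\rm in}|\lesssim k_F^4n$ and $\langle\mathcal Z_{\rm in}\rangle_0\lesssim k_F^7$.

Writing $d=(d-S)+S$ and using (3.6), we get
$$\langle\mathcal T_\flat\rangle\lesssim\langle\mathcal R\rangle+k_F^7+k_F^4n .$$
There are at most $Ck_F^4L^3$ modes with $\nu\le k_F^3$, so $n\lesssim k_F^4+k_F^{-3}\langle\mathcal T_\flat\rangle$. For small $k_F$ these inequalities give the claims. ∎

### 7.2. The Second-Order Term

**Lemma 7.3.** $\displaystyle\langle\mathcal Z\rangle=\Gamma_0\Big\langle\sum_x|\beta_x|^2\Big\rangle-E_2+O(k_F^{22/3}Y)$.

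*Proof.* Since $\beta_1\Phi=0$, a direct computation gives $\langle\mathcal Z\rangle_0=\Gamma_0\rho_0^2-E_2$. Also $\langle\sum_x|\beta_x|^2\rangle_0=\rho_0^2$. By Lemma 7.2, it remains to evaluate $\Delta\mathcal Z_{\rm out}$.

Insert (3.5), and anticommute the two factors $c^\#(\pi e^{-t\nu})$ that meet in the middle. The exchange term has the form $c^*_{x'}\gamma_x^{t*}\gamma_{x'}^{t'}c_x$, with a multiplier bounded by $C/s$. It vanishes on $\Phi$. By Lemma 7.1(a), it is at most
$$Cn\iint s^{-1}\mathfrak q_t^2\mathfrak q_{t'}^2\,dt\,dt'\lesssim k_F^4n .$$

The contracted term is $\iint\sum_P\Gamma_s(P)\,\hat\gamma_P^{t*}\hat\gamma_P^{t'}\,dt\,dt'$. Here, with $E=\nu(k)+\nu(P-k)$,
$$\Gamma_s(P)=L^{-3}\sum_k|v(k)|^2\pi(k)\pi(P-k)\,Ee^{-sE}\lesssim\mathfrak p_s^2/s .$$
We estimate its $\Delta$ by Lemma 7.1(b).

Outside the square $[0,\tau]^2$, the contribution is at most
$$Cn^{1/2}\iint_{s\ge\tau}k_Fs^{-2}\,k_F^{3/2}\,\mathfrak q_t\mathfrak q_{t'}\,dt\,dt'\lesssim k_F^{11/2}n^{1/2}.$$

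Inside the square, $\gamma^t-\beta=\beta_0^t-\beta_0^0$ has one factor whose multiplier is $O(t\delta)$. So replacing $\gamma^t$ and $\gamma^{t'}$ by $\beta$ costs at most
$$Ck_F^{9/2}n^{1/2}\iint_{[0,\tau]^2}s^{-5/2}\,s\delta\;dt\,dt'\lesssim k_F^{11/2}n^{1/2}.$$

Finally, for $|P|\le4\ell_0$,
$$\iint_{[0,\tau]^2}\Gamma_s(P)\,dt\,dt'=L^{-3}\sum_k|v|^2\pi(k)\pi(P-k)\frac{(1-e^{-\tau E})^2}E=\Gamma_0+O(k_F|\ln k_F|).$$
Indeed, the region $|k|\le10\ell_0$ and the exponential terms contribute $O(k_F)$. Elsewhere, $E^{-1}-(2\epsilon(k))^{-1}=O(k_F|k|^{-3})$.

Altogether,
$$\Delta\mathcal Z_{\rm out}=\Gamma_0\,\Delta\sum_x|\beta_x|^2+O\big(k_F^4n+k_F^{11/2}|\ln k_F|\,n^{1/2}\big).$$
Lemma 7.2 completes the proof. ∎

In the same way, Lemma 7.1(b) applies to the multiplier $\kappa(P)-\kappa(0)=O(k_F)$. Its expectation in $\Phi$ is $O(k_F^8)$, because $B_F=-B_F$. Thus
$$\Big\langle\sum_P\kappa(P)|\hat\beta_P|^2\Big\rangle=(g-\Gamma_0)\Big\langle\sum_x|\beta_x|^2\Big\rangle+O(k_F^{15/2}Y).\tag{7.2}$$

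### 7.3. The Terms at Low Momentum

**Lemma 7.4.** *Let*
$$\mathcal Q=2\operatorname{Re}\sum_x\big[(D_x-D_x^0)^*\beta_x+D_x^{\tau*}\beta_{1,x}\big]-g\sum_x|\beta_x|^2 .$$
*Then $\langle\mathcal Q\rangle=g\rho_0^2+g\rho_0(\langle Q\rangle-2\rho_0)+O(k_F^{22/3}Y)$.*

*Proof.* Consider first a normal-ordered sum $\sum_xA_1A_2A_3A_4$ of excitation operators, with bounded multipliers and norms $O(k_F^{3/2})$. Assume that it contains at least one creator and at least one annihilator.

Split each factor into the part with $\nu\le k_F^{7/3}$, which has norm $O(k_F^{5/3})$, and the rest. If all four factors are of the first kind, the expectation is $O(k_F^{10/3}n)$. Otherwise, move a factor of the second kind to its end of the product. The expectation is then $O\big(k_F^3n^{1/2}(k_F^{-7/3}\langle\mathcal T_\flat\rangle)^{1/2}\big)$. By Lemma 7.2, both bounds are $O(k_F^{22/3}Y)$. We call such sums negligible. The term $D^{\tau*}\beta_1$ consists of negligible sums.

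Every term of $D-D^0$ has a mode in $B_F$. Momentum conservation therefore confines all modes in $\sum_x(D_x-D^0_x)^*\beta_x$ to $|k|\le5\ell_0$, where $v=g+O(k_F^2)$. Up to an error $O(k_F^8)$ per site, we may replace $D-D^0$ by $g(\beta_0+\beta_2)$. Here $\beta_0=\beta_0^0$ and
$$\beta_2=c_\downarrow(1_F)c_\uparrow(\tilde\pi)+c_\downarrow(\tilde\pi)c_\uparrow(1_F),\qquad\tilde\pi=\pi1_{|k|\le5\ell_0}.$$
We are left with $g$ times
$$\sum_x\big(|\beta_{0,x}|^2+2\operatorname{Re}\beta_{2,x}^*\beta_x-|\beta_{1,x}|^2\big).$$

Normal order this expression. Each contraction gives a factor $\rho_0$. The quadratic terms that link $B_F$ with its complement vanish by momentum conservation. All quartic terms are negligible. What remains is
$$\rho_0^2L^3+\rho_0\Big(\sum_{k\notin B_F,\sigma}(2\theta_0-\theta_0^2)\,d^*_{k\sigma}d_{k\sigma}-\sum_{k\in B_F,\sigma}d^*_{k\sigma}d_{k\sigma}\Big).$$
The bracket differs from $Q-2\rho_0L^3$ only on modes with $\nu\gtrsim\delta$. This costs $\rho_0\delta^{-1}\langle\mathcal T_\flat\rangle\lesssim k_F^8Y$. ∎

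### 7.4. The Defect

**Lemma 7.5.** $\langle\mathcal D\rangle\lesssim\langle\mathcal R\rangle+k_F^8|\ln k_F|^2\,Y$.

*Proof.* We have $\mathcal N_{\rm hard}\lesssim\mathcal R$. The terms $|a_{x+y}\beta_x|^2$ contribute $O(k_F^6(k_F^3+n))$.

For the pair terms, fix $y$ and $z$. For a family $A_x$, write $|\!|\!|A|\!|\!|^2=\langle\sum_x|A_x|^2\rangle$. Let $\ell_j=2^j\ell_0$, and choose $J$ with $k_0/4<\ell_J\le k_0/2$. Let $a_y^{\le j}$ be the soft part of $a_y$ cut off by $\theta_0(2^{-j}k)$, and put $a_y^j=a_y^{\le j}-a_y^{\le j-1}$. Let $S_y^j$ be the same linear combination of the $S_{k\sigma}$.

Since $S_{k\sigma}=0$ for $|k|>k_0/4$, we have $|\!|\!|a_y-a_y^{\le J}|\!|\!|^2\lesssim\langle\mathcal R\rangle$. It is therefore enough to study
$$a_z^{\le J}a_y^{\le J}=a_z^{\le0}a_y^{\le0}+\sum_{j=1}^J\big(a_z^{\le j}a_y^j-a_y^{\le j-1}a_z^j\big).$$
Take $y$ of spin up and $z$ of spin down. The opposite case follows by antisymmetry. For equal spins, or for hole labels, the estimates are the same and all main terms vanish.

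The first term equals $\overline{f_y(0)f_z(0)}\,\beta$, up to $O(\langle y\rangle\langle z\rangle k_F^4)$ in norm. In the sum, write
$$a_z^{\le j}a_y^j=a_z^{\le j}(a_y^j-S_y^j)-S_y^j\,a_z^{\le j}+\{a_z^{\le j},S_y^j\},\tag{7.3}$$
and likewise with $y$ and $z$ exchanged. We treat the three terms in turn.

*First term.* We have $\|a^{\le j}\|\lesssim\ell_j^{3/2}$, and $\nu\gtrsim\ell_j^2$ on the $j$-th shell. The total contribution to $|\!|\!|\cdot|\!|\!|$ is at most
$$C\sum_j\ell_j^{1/2}\langle\mathcal R\rangle^{1/2}\lesssim\langle\mathcal R\rangle^{1/2}.$$

*Second term.* On the $j$-th shell, the multiplier in (3.5) is smooth on the scale $\ell_j$. Its kernel has $\ell^1$ norm $O(e^{-ct\ell_j^2})$. Thus
$$\|S_y^j\|\lesssim k_F^3\int_0^\infty e^{-ct\ell_j^2}\,\mathfrak p_t\,dt\lesssim k_F^3\ell_j^{-1/2}.$$
The total contribution is $O\big(k_F^{5/2}(k_F^3+n)^{1/2}\big)$.

*Third term.* Let $E=\nu(k)+\nu(P-k)$. In Fourier variables, the anticommutators add up to $-\int_0^\infty m_t(P)\,\hat\gamma_P^t\,dt$, where
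$$m_t(P)=L^{-3}\sum_k\big(1-\theta_0(k)\theta_0(P-k)\big)\,\pi(k)\pi(P-k)\,v(k)\,\overline{f_y(k)f_z(P-k)}\;e^{-tE}.$$
In this sum $E\gtrsim|k|^2+k_F^2$. Since $\|\gamma^t-\beta\|\lesssim tk_F^5$, replacing $\gamma^t$ by $\beta$ costs at most
$$Ck_F^5\int(|k|^2+k_F^2)^{-2}dk\lesssim k_F^4 .$$
As in the proof of Lemma 7.3, for $|P|\le4\ell_0$,
$$\int_0^\infty m_t(P)\,dt=L^{-3}\sum_{k\ne0}\frac{v(k)\,\overline{f_y(k)f_z(-k)}}{2\epsilon(k)}+O\big(\langle z\rangle k_F|\ln k_F|\big).$$
By the formula for $\hat\psi$, this main term and the one from $a_z^{\le0}a_y^{\le0}$ combine to $\psi(y,z)\beta$, up to $o(1)$.

We have shown that
$$|\!|\!|B(y,z)-\psi(y,z)\beta|\!|\!|^2\lesssim\langle\mathcal R\rangle+k_F^5n+\langle y\rangle^2\langle z\rangle^2k_F^8|\ln k_F|^2 .$$
Summing against $\varpi(y)\varpi(z)$ and using Lemma 7.2 proves the lemma. ∎

*Proof of Proposition 3.3.* Insert (7.1) into (3.3). By Lemma 7.3 and (7.2), the two terms containing $\Gamma_0$ cancel. This leaves
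$$\langle\mathcal H\rangle=2L^{-3}\sum_{B_F}\epsilon+\delta(\langle Q\rangle-2\rho_0)+\langle\mathcal R\rangle+E_2+\langle\mathcal Q\rangle+\langle\mathcal E\rangle+O(k_F^{22/3}Y).$$
Lemmas 7.4 and 7.5 now give the stated formula, with
$$|\langle\mathcal E'\rangle|\le C\big(|\lambda|+k_F^{1/3}\big)\langle\mathcal R\rangle+Ck_F^{22/3}.$$
The constant is independent of $\lambda$, $k_F$, $L$ and $\Psi$. For small $\lambda$ and $k_F$, the coefficient of $\langle\mathcal R\rangle$ is at most $\frac12$. ∎
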